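\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Trotter Product Formulas of Polylogarithmic Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

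\begin{abstract}
We study the approximation of a unitary operator $e^{X_1+\dots+X_d}$ by a
single product of exponentials $e^{aX_i}$ whose coefficients are real and do
not depend on the operators. The main result is an explicit product which
reaches accuracy $\varepsilon$ with $\log^{2+o(1)}(1/\varepsilon)$ factors.
The bound given by Suzuki's formulas, at their best order, is
$\exp(O(\sqrt{\log(1/\varepsilon)}))$. The error is controlled by nested
commutators alone, and the exponent $2$ is optimal among formulas whose
intermediate times stay bounded. The proof gives a faster analogue of the almost
multiplicative function theorem for pre-flows in \cite{Driver} by letting the
partition run back and forth.
\end{abstract}
\subjclass[2020]{81P68 (primary), 65P10, 41A25, 60L20}
\keywords{Product formulas, Hamiltonian simulation, Approximate flows}
\maketitle
\tableofcontents

\section{Introduction}\label{sec.1}

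\subsection{Overview}

Let $X_1,\dots,X_d$ be bounded skew-adjoint operators on a Hilbert space and
let $X:=X_1+\dots+X_d$. When the groups $e^{tX_i}$ are easy to apply and
$e^{tX}$ is not, one tries to build the latter out of the former. The usual
building block is the Strang product,
\begin{equation}\label{e.strang}
S(t):=e^{tX_1/2}\cdots e^{tX_d/2}\,e^{tX_d/2}\cdots e^{tX_1/2},
\end{equation}
for which the following estimate is classical, see for example \cite{CSTWZ}.

\begin{theorem}\label{thm.strang}
There is an absolute constant $C$ such that, if $\sum_i\|X_i\|\le\tau$, then
$\|S(1/n)^n-e^{X}\|\le C\tau^3/n^2$ for all $n\in\mathbb{N}$.
\end{theorem}

For fixed $d$ and $\tau$ this gives accuracy $\varepsilon$ with
$O(\varepsilon^{-1/2})$ exponentials. Products of this kind are the splitting
methods of numerical analysis \cite{BCM,HLW}, and since Lloyd \cite{Lloyd}
they have been a basic method for simulating quantum dynamics. Yoshida
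\cite{Yoshida} and Suzuki \cite{Suzuki} found formulas of every order, with a
number of factors which is exponential in the order. By optimizing the order
of Suzuki's formulas, Berry, Ahokas, Cleve and Sanders \cite{BACS} reached
accuracy $\varepsilon$ with
\begin{equation}\label{e.bacs}
\exp\Big(O\big(\sqrt{\log(1/\varepsilon)}\big)\Big)
\end{equation}
exponentials. As far as we know, Eq. (\ref{e.bacs}) has remained the best
bound for products with operator independent coefficients.

A cost polynomial in $\log(1/\varepsilon)$ has since been obtained by leaving
this class. The algorithms of \cite{BCCKS,LC}, and the multi-product formulas
of \cite{LKW,Mizuta}, use auxiliary registers and controlled operations. The
extrapolation methods of \cite{RWW,WW} combine the outcomes of several
experiments, so they return numbers rather than the evolved state. The
Solovay--Kitaev theorem produces a single product, but one which depends on
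the matrices and whose length bound depends on their size. This leaves the
following problem.

\begin{question}\label{q}
Can a single product of the $e^{aX_i}$, with real coefficients which do not
depend on the $X_i$, reach accuracy $\varepsilon$ with a number of factors
polynomial in $\log(1/\varepsilon)$?
\end{question}

We show that the answer is yes (Corollary \ref{cor.main}), that the
commutator scaling of the error known for fixed order formulas \cite{CSTWZ}
survives (Theorem \ref{thm.comm}), and that our number of factors is nearly
optimal when the intermediate times are bounded (Theorem \ref{thm.lower}).

Our formalism comes from Driver's construction of rough flows \cite{Driver},
which builds on Bailleul \cite{Bailleul} and Lyons \cite{Lyons}. There a one
step approximation is treated as a \emph{pre-flow}, $\mu_{t,s}$, defined for
both orders of $s$ and $t$ and satisfying $\mu_{s,t}=\mu_{t,s}^{-1}$. The true
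flow is recovered by multiplying $\mu$ along oriented partitions. The algebra
is done once in the tensor algebra, and is carried over to the flows by
estimates which only involve brackets. Our argument has a similar outline, but we
multiply along a partition which crosses the time interval many times in
alternating directions. Two facts make this useful. First, the product along
a smoothly graded partition is exponentially close to a holomorphic function,
$F(w)$, of the mesh parameter $w$, and $F(0)$ is exponentially close to the
true flow. Second, $F(0)$ is exponentially close to an alternating
\emph{product} of values of $F$ at real points which are not too near to $0$.

\subsection{Basic Notations}

The letters $c$ and $C$ denote positive absolute constants which may change
from line to line. Any further dependence is indicated.

\begin{definition}[Product formulas]
A \textbf{product formula of length} $N$ is an expression,
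$W=e^{a_NX_{i_N}}\cdots e^{a_1X_{i_1}}$, with fixed $a_j\in\R$ and
$i_j\in\{1,\dots,d\}$. For $R\ge1$ we say $W$ is $R$\textbf{-confined} if all
of its intermediate times, $\sum_{j\le k:\,i_j=i}a_j$, lie in $[-R,R]$.
\end{definition}

\begin{notation}[Bracket norms]
For $I=(i_1,\dots,i_k)\in\{1,\dots,d\}^k$ let $|I|:=k$ and
\[
X_{[I]}:=\ad_{X_{i_1}}\cdots\ad_{X_{i_{k-1}}}X_{i_k},\qquad
\alpha_k:=\sum_{|I|=k}\|X_{[I]}\|.
\]
\end{notation}

\begin{definition}[Analytic pre-flows]\label{def.preflow}
Let $\cA$ be a complex Banach algebra with a unit of norm one and let
$D:=\{z\in\C:|z|<2\}$. An \textbf{analytic pre-flow of size} $\eta$ is a
holomorphic map $\mu:D\times D\to\cA$ such that
\[
\mu_{t,s}\,\mu_{s,t}=1\quad\text{and}\quad\|\mu_{t,s}-1\|\le\eta|t-s|
\quad\forall~s,t\in D.
\]
Its \textbf{flow} is the solution to
$\partial_t\varphi_{t,s}=H(t)\varphi_{t,s}$ with $\varphi_{s,s}=1$, where
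$H(s):=\partial_t\mu_{t,s}|_{t=s}$. Note that $\|H(s)\|\le\eta$.
\end{definition}

\begin{definition}[Zigzag partitions]
A \textbf{zigzag partition from $s$ to $t$} is a finite sequence,
$\pi=(s_0,\dots,s_n)$, of points in $[0,1]$ with $s_0=s$ and $s_n=t$. It need
not be monotone. We let $\#(\pi):=n$, $\ell(\pi):=\sum_k|s_k-s_{k-1}|$, and
\[
\mu^\pi:=\mu_{s_n,s_{n-1}}\cdots\mu_{s_2,s_1}\mu_{s_1,s_0}.
\]
Reversing $\pi$ replaces $\mu^\pi$ by its inverse.
\end{definition}

The almost multiplicative function (AMF) theorem of \cite[Section 2]{Driver}
obtains $\varphi_{1,0}$ as the limit of $\mu^\pi$ along monotone partitions.
Even for analytic pre-flows that limit is approached slowly.

\begin{example}
Let $\cA=\C$ and $\mu_{t,s}=e^{\gamma(t-s)^3}$ with $\gamma>0$ small, so that
$\varphi\equiv1$. If $\pi$ increases from $0$ to $1$, H\"older's inequality
gives $\mu^\pi-1\ge\gamma/\#(\pi)^2$. This is a simple case of the need for
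backward steps found by Sheng \cite{Sheng} and Suzuki \cite{Suzuki}.
\end{example}

Here are the partitions that we will use instead.

\begin{notation}[The partitions $\pi_K$]\label{not.piK}
Let $K\ge3$ be an odd integer, $L:=4\sinh^{-1}(K)$, and
\begin{equation}\label{e.sigma}
\sigma(x):=\frac{1}{1+e^{-\sinh(x/4)}}.
\end{equation}
For real $w\neq0$ put $h:=|w|$ and $n:=\lceil L/h\rceil$, and let $\pi(w)$ be
the increasing partition,
\[
\pi(w):=\big(0,\ \sigma(-nh),\ \sigma((1-n)h),\ \dots,\ \sigma(nh),\ 1\big).
\]
For $0\le j\le K-1$ let
\begin{equation}\label{e.nodes}
w_{2j}:=\frac1{2K}\sin\frac{2\pi j}{K}\quad\text{and}\quad
w_{2j+1}:=\frac1{2K}\sin\frac{2\pi(j+\frac14)}{K}.
\end{equation}
Since $K$ is odd, $w_0$ is the only one of these numbers which vanishes. We
define $\pi_K$ to be the zigzag partition from $0$ to $1$ which runs forward
through $\pi(w_1)$, backward through $\pi(w_2)$, forward through $\pi(w_3)$,
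and so on, ending with a forward run through $\pi(w_{2K-1})$.
\end{notation}

\subsection{Statement of the Main Results}

\begin{theorem}[Accelerated AMF theorem]\label{thm.amf}
There are absolute constants $\eta_0\in(0,1/8]$ and $C<\infty$ such that, for
every odd $K\ge3$;
\begin{enumerate}
\item $\#(\pi_K)\le CK^2\log^2K$ and $\ell(\pi_K)=2K-1$, and
\item every analytic pre-flow of size $\eta_0$ satisfies
\begin{equation}\label{e.amf}
\|\mu^{\pi_K}-\varphi_{1,0}\|\le Ce^{-K/4}.
\end{equation}
\end{enumerate}
\end{theorem}

Writing $\pi_K=(s_0,\dots,s_n)$, the associated product formula is
\begin{equation}\label{e.WK}
W_K(t):=S\big(t(s_n-s_{n-1})\big)\cdots S\big(t(s_1-s_0)\big).
\end{equation}
Its length is at most $CdK^2\log^2K$.

\begin{theorem}[Commutator bound]\label{thm.comm}
There are absolute constants $c_0>0$ and $C<\infty$ with the following
property. Let $K\ge3$ be odd, let $\Gamma,\lambda>0$, and let $X_1,\dots,X_d$
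be bounded skew-adjoint operators such that $\alpha_k\le\Gamma\lambda^k$ for
$2\le k\le K$. Then for all $T>0$ and all integers $r\ge\lambda T/c_0$,
\begin{equation}\label{e.comm}
\|W_K(T/r)^r-e^{TX}\|\le Cr\,\Gamma e^{-K/4}.
\end{equation}
\end{theorem}

\begin{corollary}[Polylogarithmic length]\label{cor.main}
Let $\tau>0$, $0<\varepsilon\le e^{-3}$, and $p:=\log((1+\tau)/\varepsilon)$.
There is a $1$-confined product formula, $W$, depending only on
$(d,\tau,\varepsilon)$ and of length at most
\[
Cd\,(1+\tau)\,p^2\log^2p,
\]
such that $\|W-e^X\|\le\varepsilon$ for all skew-adjoint $X_1,\dots,X_d$ with
$\sum_i\|X_i\|\le\tau$.
\end{corollary}

\begin{proof}
As $\alpha_k\le(2\tau)^k$, Theorem \ref{thm.comm} applies with $\Gamma=T=1$,
$\lambda=2\tau$, and $r=\lceil2\tau/c_0\rceil$. The right side of Eq.
(\ref{e.comm}) is at most $\varepsilon$ for some odd $K\le Cp$, and we take
$W=W_K(1/r)^r$. This is a product of Strang steps along a zigzag partition
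from $0$ to $1$. During a step from $s$ to $t$ the intermediate times are
$s$, $(s+t)/2$ and $t$, so $W$ is $1$-confined.
\end{proof}

This answers Question \ref{q}. The next theorem limits any further
improvement.

\begin{theorem}[Lower bounds]\label{thm.lower}
Let $d=2$, $0<\varepsilon\le e^{-3}$, and $p:=\log(1/\varepsilon)$. Suppose
that $W$ is a product formula of length $N$ with
$\|W-e^{X_1+X_2}\|\le\varepsilon$ for all skew-Hermitian $2\times2$ matrices
$X_1,X_2$ of norm at most one. Then;
\begin{enumerate}
\item $N\ge c\,p/\log p$, and
\item $N\ge c(R)\,p^2/\log^2p$ if $W$ is $R$-confined.
\end{enumerate}
\end{theorem}

Thus, for every fixed $R\ge1$, the shortest $R$-confined formula of accuracy
$\varepsilon$ has length $\log^{2+o(1)}(1/\varepsilon)$.

\begin{remark}
Without confinement we only locate the optimal exponent between $1$ and $2$.
We do not assert that $W_K$ has high order in the classical sense. It
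satisfies the order conditions up to exponentially small errors, see Lemma
\ref{lem.coef}. No attempt has been made to optimize the constants.
\end{remark}

\subsection{Examples}

\begin{example}[Local Hamiltonians]
Consider $n$ qubits and let each $X_i$ be a sum of mutually commuting
skew-adjoint terms, each acting on at most $\kappa$ qubits. Suppose that the
norms of all the terms acting on any one qubit add up to at most $J$. A nested
bracket of $j$ terms acts on at most $j\kappa$ qubits, and so
\[
\alpha_k\le nJ\prod_{j=1}^{k-1}(2j\kappa J)\le n(2\kappa JK)^k
\quad\text{for }k\le K.
\]
Take $\Gamma=n$ and $\lambda=2\kappa JK$ in Theorem \ref{thm.comm}. For
$\varepsilon\le e^{-3}$ we obtain $e^{TX}$ to accuracy $\varepsilon$ with at
most
\[
Cd\,(1+\kappa JT)\,p^3\log^2p\ \text{ factors, where }\
p:=\log\frac{n(1+\kappa JT)}{\varepsilon}.
\]
For nearest neighbor interactions on any graph of bounded degree, an edge
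coloring makes $d$ bounded and each factor one layer of two qubit gates. This
should be compared with the $(nT)^{1+o(1)}\varepsilon^{-o(1)}$ gates given by
product formulas in \cite{CS}. A polylogarithmic overhead was obtained on
Euclidean lattices in \cite{HHKL} by an algorithm with auxiliary qubits.
\end{example}

\begin{example}[Time dependent generators]
Let $X_i(z)$ be holomorphic within distance $\rho$ of $[0,T]$, skew-adjoint
for real $z$, and such that $\sum_i\|X_i(z)\|\le\Lambda$. Cut $[0,T]$ into $r$
intervals, $[t_0,t_0+\delta]$, with
$\delta\le\min(\rho/2,\eta_0/(2\Lambda))$. On each of them let $\mu_{t,s}$ be
the product $S(\delta(t-s))$ formed from the operators
$X_i(t_0+\delta(t+s)/2)$. This is an analytic pre-flow of size $\eta_0$ whose
flow is the rescaled propagator of $\sum_iX_i(\cdot)$. By Theorem
\ref{thm.amf} and unitarity, $CdrK^2\log^2K$ exponentials approximate the
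propagator over $[0,T]$ to within $Cre^{-K/4}$.
\end{example}

The same coefficients also work for nonlinear flows. Since only compositions
are used, the approximation preserves any symplectic form or volume which is
preserved by the given vector fields.

\begin{corollary}[Flows on manifolds]\label{cor.flow}
Let $V_1,\dots,V_d$ be real analytic vector fields on a closed real analytic
Riemannian manifold, $M$, let $V:=\sum_iV_i$, and let $T>0$. There is a
constant $C'$, depending on these data, such that for all $p\ge3$ some
composition of at most $C'p^3\log^2p$ maps of the form $e^{aV_i}$ with
$a\in\R$ is uniformly within distance $e^{-p}$ of $e^{TV}$.
\end{corollary}

\subsection{Attributions}

Besides the formalism of \cite{Driver}, several known ideas enter the proofs. The grading in
Eq. (\ref{e.sigma}) is the double exponential substitution of Takahasi and
Mori \cite{TM}. Theorem \ref{thm.mesh} is a noncommutative relative of the
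exponential accuracy of the trapezoidal rule \cite{TW} and of backward error
analysis \cite[Chapter IX]{HLW}. \emph{Linear} extrapolation in the step size
from Chebyshev type nodes is used in \cite{LKW,RWW,WW}. That trigonometric
spacing can cancel exponentially many noncommutative terms at once was
discovered in dynamical decoupling by Uhrig \cite{Uhrig} and Yang and Liu
\cite{YL}, and this suggested Theorem \ref{thm.interp}. Lemma \ref{lem.taylor}
is known, see \cite{EPR,CSTWZ}. Testing against the square of a polynomial
which vanishes at the nodes, as in Section \ref{sec.6}, is the classical way
to bound the size of a cubature rule from below.

\section{An almost multiplicative function theorem with complex mesh}
\label{sec.2}

Throughout this section $K\ge3$ is odd and $\mathbb{D}:=\{w\in\C:|w|<1/K\}$.

\subsection{Product Estimates}

If $a_j,b_j\in\cA$ have norm at most $\beta$, then changing one factor at a
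time shows
\begin{equation}\label{e.tele}
\|a_n\cdots a_1-b_n\cdots b_1\|\le\beta^{n-1}\sum_{j=1}^n\|a_j-b_j\|.
\end{equation}
If $\mu$ is an analytic pre-flow of size $\eta$ and $\pi$ is a zigzag
partition, then expanding the product gives
\begin{equation}\label{e.length}
\|\mu^\pi-1\|\le\prod_k\big(1+\eta|s_k-s_{k-1}|\big)-1\le e^{\eta\ell(\pi)}-1.
\end{equation}

\subsection{Summation Kernels}

We write $\hat f(\xi)=\int_\R f(x)e^{-i\xi x}dx$. Fix once and for all a
smooth function $\chi$ which is supported in $[-2,2]$ and equals $1$ on
$[-1,1]$. The next lemma inverts the difference quotient with step $w$ on low
frequencies, in a way that makes sense for complex $w$.

\begin{lemma}\label{lem.kernel}
Let $g_0$ be the Schwartz function with $\hat g_0(\xi)=\chi(\xi/K)$. There is
a continuous function, $\mathbb{D}\times\R\ni(w,x)\to\Theta_w(x)\in\C$, which
is holomorphic in $w$ and such that;
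\begin{enumerate}
\item $|\Theta_w(x)|\le C_1$ for an absolute constant $C_1\ge1$,
\item $\Theta_w(-\infty)=0$ and $\Theta_w(+\infty)=1$, and
\item $\Theta_0'=g_0$, and $\Theta_w(x+w)-\Theta_w(x)=wg_0(x)$ for real
$w\in\mathbb{D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\beta(\zeta):=i\zeta/(e^{i\zeta}-1)$ is holomorphic for
$|\zeta|<2\pi$, with $\beta(0)=1$. Define $g_w$ by
$\hat g_w(\xi)=\chi(\xi/K)\beta(w\xi)$, that is,
\[
g_w(x)=\frac K{2\pi}\int_{-2}^2\chi(\xi)\beta(Kw\xi)e^{iK\xi x}d\xi.
\]
Here $|Kw\xi|\le2$, so $\xi\to\chi(\xi)\beta(Kw\xi)$ and its first two
derivatives are bounded by an absolute constant. Two integrations by parts
give $|g_w(x)|\le CK/(1+K^2x^2)$. As $\int g_w=\hat g_w(0)=1$, the function
$\Theta_w(x):=\int_{-\infty}^xg_w$ has the stated regularity and satisfies
items 1. and 2. For real $w\ne0$, the Fourier transform of
$x\to w^{-1}\int_x^{x+w}g_w$ is
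\[
\frac{e^{iw\xi}-1}{iw\xi}\,\hat g_w(\xi)=\chi(\xi/K),
\]
which proves item 3.
\end{proof}

\subsection{Continuation in the Mesh}

\begin{theorem}\label{thm.mesh}
There is an absolute constant $\eta_0\in(0,1/8]$ such that to each analytic
pre-flow, $\mu$, of size $\eta_0$ there is a holomorphic function
$F:\mathbb{D}\to\cA$ satisfying;
\begin{enumerate}
\item $\|F(w)-1\|\le1/10$ for all $w\in\mathbb{D}$,
\item $\|F(0)-\varphi_{1,0}\|\le Ce^{-K}$, and
\item $\|F(w)-\mu^{\pi(w)}\|\le Ce^{-K}$ for all real
$w\in\mathbb{D}\setminus\{0\}$.
\end{enumerate}
\end{theorem}

\begin{proof}\textbf{(1) Construction of $F$.} Let $\Sigma:=\{z:|\im z|<3/2\}$. By Lemma
\ref{lem.sigma} of the Appendix, on the strip $|\im z|\le2$ the function
$\sigma$ is holomorphic, takes values in $D$, and satisfies
$|\sigma'(z)|\le Ce^{-|\re z|}$. Since $\mu_{s,s}=1$, the function
\[
B(z,w):=\frac{\mu_{\sigma(z+w),\sigma(z)}-1}{w},\qquad
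B(z,0):=\sigma'(z)H(\sigma(z)),
\]
is holomorphic on $\Sigma\times\mathbb{D}$, and
$\|B(z,w)\|\le C_2\eta_0e^{-|\re z|}$ for an absolute constant $C_2$. We now
fix
\[
\eta_0:=\min\big(1/8,\ 1/(40C_1C_2)\big).
\]
On the Banach space of bounded holomorphic maps,
$Y:\Sigma\times\mathbb{D}\to\cA$, consider the operator
\[
(\mathcal{K}Y)(z,w):=\int_\R\Theta_w(x)B(z-x,w)Y(z-x,w)\,dx.
\]
The integral converges locally uniformly, so $\mathcal{K}Y$ is holomorphic,
and $\|\mathcal{K}\|\le2C_1C_2\eta_0\le1/20$. Hence $Y=1+\mathcal{K}Y$ has a
solution with $\sup\|Y\|\le2$. Let
\[
f:=BY\quad\text{and}\quad F(w):=1+\int_\R f(x,w)\,dx.
\]
Then
\begin{equation}\label{e.f}
\|f(z,w)\|\le\tfrac1{20}e^{-|\re z|},
\end{equation}
so $F$ is holomorphic and item 1. holds.

For the rest of the proof $w$ is real and is dropped from the arguments of
$B$, $Y$ and $f$. On the real line we have $Y=1+\Theta_w*f$, and so by
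dominated convergence,
\begin{equation}\label{e.limits}
Y(-\infty)=1\quad\text{and}\quad Y(+\infty)=F(w).
\end{equation}

\textbf{(2) The defect.} Let $E:=g_0*f-f$. By item 3. of Lemma
\ref{lem.kernel},
\begin{align}
Y(x+w)&=\mu_{\sigma(x+w),\sigma(x)}Y(x)+wE(x)&&\text{if }w\ne0,
\label{e.diff}\\
Y'(x)&=\sigma'(x)H(\sigma(x))Y(x)+E(x)&&\text{if }w=0.\label{e.ode}
\end{align}
Eq. (\ref{e.f}) allows us to move the contour in the Fourier integral of
$x^jf(x)$ to the line $\im z=-\operatorname{sgn}\xi$. This gives
$\|\hat f^{(j)}(\xi)\|\le Ce^{-|\xi|}$ for $j=0,1,2$. The function
$\hat E(\xi)=(\chi(\xi/K)-1)\hat f(\xi)$ obeys the same bounds and vanishes
for $|\xi|\le K$. By Fourier inversion,
\begin{equation}\label{e.defect}
(1+x^2)\|E(x)\|\le\frac1{2\pi}\int_\R\big(\|\hat E\|+\|\hat E''\|\big)d\xi
\le Ce^{-K}.
\end{equation}

\textbf{(3) The case $w=0$.} By Eq. (\ref{e.ode}), the derivative of
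$\varphi_{1,\sigma(x)}Y(x)$ is $\varphi_{1,\sigma(x)}E(x)$. Integrating over
$\R$, and using Eqs. (\ref{e.limits}) and (\ref{e.defect}) along with
$\|\varphi_{1,s}\|\le e^{\eta_0}$, proves item 2.

\textbf{(4) The case $w\neq0$.} Let $h:=|w|$ and
$m_j:=\mu_{\sigma((j+1)h),\sigma(jh)}$ for $j\in\Z$. We claim that
\begin{equation}\label{e.step}
\|Y((j+1)h)-m_jY(jh)\|\le\frac{Che^{-K}}{1+j^2h^2}.
\end{equation}
If $w>0$ this follows from Eq. (\ref{e.diff}) at $x=jh$. If $w<0$, Eq.
(\ref{e.diff}) at $x=(j+1)h$ reads
\[
Y(jh)=m_j^{-1}Y((j+1)h)-hE((j+1)h),
\]
and the claim follows on multiplying by $m_j$.

By Eq. (\ref{e.length}), any product of consecutive $m_j$ has norm at most
$e^{\eta_0}$. Letting $\Pi_J:=m_{J-1}\cdots m_{-J}$ and telescoping Eq.
(\ref{e.step}), we find
\[
\|Y(Jh)-\Pi_JY(-Jh)\|\le Ce^{-K}\sum_{j\in\Z}\frac h{1+j^2h^2}\le Ce^{-K}.
\]
Therefore, by Eq. (\ref{e.limits}),
\begin{equation}\label{e.limsup}
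\limsup_{J\to\infty}\|F(w)-\Pi_J\|\le Ce^{-K}.
\end{equation}
It remains to cut off the tails. With $n=\lceil L/h\rceil$ we have
$\sigma(-nh)=1-\sigma(nh)\le e^{-K}$. Both $\mu^{\pi(w)}$ and $\Pi_J$ with
$J\ge n$ are of the form $a\,\Pi_n\,a'$, where $a$ and $a'$ are products of
$\mu$ along partitions with $\ell\le e^{-K}$. By Eq. (\ref{e.length}) both are
within $Ce^{-K}$ of $\Pi_n$. Combined with Eq. (\ref{e.limsup}) this proves
item 3.
\end{proof}

\section{Multiplicative interpolation and proof of Theorem \ref{thm.amf}}
\label{sec.3}

The next lemma contains the cancellation on which the paper rests. It makes no
commutativity assumption.

\begin{lemma}[Closing lemma]\label{lem.close}
Let $G$ be a $2\pi$-periodic $\cA$-valued function which is holomorphic near
the strip $|\im\theta|\le1$. Suppose that $G(0)=1$ and that on this strip,
\[
G(-\theta)=G(\theta)^{-1}\quad\text{and}\quad\|G(\theta)\|\le e^{1/4}.
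\]
If $K\ge3$ is odd, $h:=2\pi/K$, and
\[
P(\theta):=G(\theta+(K-1)h)\cdots G(\theta+h)G(\theta),
\]
then $\|P(\theta)-1\|\le5e^{-K/4}$ for all $\theta\in\R$.
\end{lemma}

\begin{proof}
We have $G((K-j)h)=G(jh)^{-1}$. As $K-1$ is even, the factors of
$G((K-1)h)\cdots G(h)$ cancel in pairs, starting from the middle. Thus
$P(0)=1$. By periodicity,
\[
P(\theta+h)=G(\theta)P(\theta)G(\theta)^{-1},
\]
and hence $P=1$ on $h\Z$. These points are exactly the zeros of
$\sin(K\theta/2)$, all of which are simple. So
$(P(\theta)-1)/\sin(K\theta/2)$ is holomorphic and $4\pi$-periodic on the
strip. When $|\im\theta|=1$ we have $\|P(\theta)\|\le e^{K/4}$ and
$|\sin(K\theta/2)|\ge\sinh(K/2)$. The maximum principle now gives, for real
$\theta$,
\[
\|P(\theta)-1\|\le\frac{e^{K/4}+1}{\sinh(K/2)}\le5e^{-K/4}.\qedhere
\]
\end{proof}

\begin{theorem}[Multiplicative interpolation]\label{thm.interp}
Let $K\ge3$ be odd and let $F:\mathbb{D}\to\cA$ be holomorphic with
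$\|F-1\|\le1/10$. Then, with $w_j$ as in Eq. (\ref{e.nodes}),
\[
\big\|F(w_{2K-1})F(w_{2K-2})^{-1}\cdots F(w_3)F(w_2)^{-1}F(w_1)-F(0)\big\|
\le6e^{-K/4}.
\]
\end{theorem}

\begin{proof}
The values of $F$ are invertible, and $\|F^{\pm1}\|\le10/9\le e^{1/8}$. Let
$h:=2\pi/K$,
\[
\Phi(\theta):=F\Big(\frac{\cos(\theta-h/8)}{2K}\Big),\quad\text{and}\quad
G(\theta):=\Phi(-\theta)\Phi(\theta)^{-1}.
\]
Since $|\cos z|\le\cosh1<2$ when $|\im z|\le1$, the function $G$ satisfies the
hypotheses of Lemma \ref{lem.close}. For $\theta_j:=jh+h/8-\pi/2$ we have
\[
\cos(\theta_j-h/8)=\sin(jh)\quad\text{and}\quad
\cos(-\theta_j-h/8)=\sin(jh+h/4),
\]
so that $G(\theta_j)=F(w_{2j+1})F(w_{2j})^{-1}$. Because $w_0=0$, the
alternating product in the statement is $P(\theta_0)F(0)$, and the result
follows from Lemma \ref{lem.close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.amf}]
Let $\eta_0$ and $F$ be as in Theorem \ref{thm.mesh} and write
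$\mu_j:=\mu^{\pi(w_j)}$. By the definition of $\pi_K$,
\[
\mu^{\pi_K}=\mu_{2K-1}\,\mu_{2K-2}^{-1}\cdots\mu_3\,\mu_2^{-1}\mu_1.
\]
The elements $F(w_j)^{\pm1}$ and, by Eq. (\ref{e.length}), $\mu_j^{\pm1}$ have
norm at most $e^{1/8}$. Theorem \ref{thm.mesh} and the identity
$a^{-1}-b^{-1}=a^{-1}(b-a)b^{-1}$ give
$\|\mu_j^{\pm1}-F(w_j)^{\pm1}\|\le Ce^{-K}$. Using in turn Eq.
(\ref{e.tele}), Theorem \ref{thm.interp}, and item 2. of Theorem
\ref{thm.mesh}, we conclude that
\[
\|\mu^{\pi_K}-\varphi_{1,0}\|\le CKe^{K/4}e^{-K}+6e^{-K/4}+Ce^{-K}
\le Ce^{-K/4}.
\]

We now count the steps. There are $2K-1$ monotone runs across $[0,1]$, so
$\ell(\pi_K)=2K-1$. The numbers $2Kw_j$ with $j\ge1$ are of the form
$\sin(\pi m/(2K))$ for distinct $m\in\{1,\dots,4K-1\}$ congruent to $0$ or $1$
modulo $4$. In particular $m\ne2K$. If $k\in\{1,\dots,K\}$ is the distance
from $m$ to $2K\Z$, then $|\sin(\pi m/(2K))|\ge k/K$, and each $k$ occurs at
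most four times. Since $\#(\pi(w))\le4+2L/|w|$ and $L\le4\log(3K)$,
\[
\#(\pi_K)\le8K+2L\cdot2K\cdot4\sum_{k=1}^K\frac Kk\le CK^2\log^2K.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm.comm}}\label{sec.4}

\subsection{Estimates in the Tensor Algebra}

\begin{notation}
Let $x_1,\dots,x_d$ be noncommuting letters, $x:=\sum_ix_i$, and
$x_I:=x_{i_1}\cdots x_{i_k}$. For a formal series $a=\sum_Ia_Ix_I$ with
complex coefficients, let $a_k$ be its part of degree $k$,
\[
|a_k|:=\max_{|I|=k}|a_I|,\quad\text{and}\quad\|a\|:=\sum_{k\ge0}|a_k|.
\]
Since $|a_kb_l|=|a_k||b_l|$, the series of finite norm form a Banach algebra,
$\cT$, in which $\|x\|=1$. We write $\bS(z)$ and $\bW(z)$ for the products in
Eqs. (\ref{e.strang}) and (\ref{e.WK}) with $X_i$ replaced by $x_i$ and $t$ by
$z\in\C$. Finally let $b:=\eta_0/2\le1/16$.
\end{notation}

Each letter appears in two factors of $\bS(z)$. The coefficient of a word of
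length $k$ is therefore a sum of at most $2^k$ terms, each of modulus at most
$|z/2|^k$. Hence, whatever the value of $d$,
\begin{equation}\label{e.Sbound}
\|\bS(z)-1\|\le2|z|\quad\text{for }|z|\le1/2.
\end{equation}

Let us write out $\bW(z)=e^{za_Ny_N}\cdots e^{za_1y_1}$ with $a_j\in\R$ and
$y_j\in\{x_1,\dots,x_d\}$. Differentiating gives
\begin{equation}\label{e.Omega}
\Omega(z):=\bW'(z)\bW(z)^{-1}
=\sum_{j=1}^Ne^{za_N\ad_{y_N}}\cdots e^{za_{j+1}\ad_{y_{j+1}}}(a_jy_j).
\end{equation}
Thus $\Omega(z)=\sum_{k\ge1}z^{k-1}\Omega_k$, where $\Omega_k$ is a
homogeneous Lie polynomial of degree $k$. Since $\pi_K$ goes from $0$ to $1$,
we have $\Omega_1=x$.

\begin{lemma}[Approximate order conditions]\label{lem.coef}
We have
\begin{align}
\|\bW(z)-e^{zx}\|&\le Ce^{-K/4}&&\text{for }|z|\le b,\text{ and}
\label{e.coef1}\\
|\Omega_k|&\le Ce^{-K/4}(2/b)^{k}&&\text{for }k\ge2.\label{e.coef2}
\end{align}
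\end{lemma}

\begin{proof}
If $|z|\le b$, then by Eq. (\ref{e.Sbound}), $\mu_{t,s}:=\bS(z(t-s))$ is an
analytic pre-flow of size $\eta_0$ in $\cT$. Its flow is $e^{(t-s)zx}$, and
so Eq. (\ref{e.coef1}) is a case of Eq. (\ref{e.amf}).

Next we note that $\|\bW(z)^{-1}\|\le C$ for $|z|\le b$. When $K$ exceeds an
absolute constant this follows from Eq. (\ref{e.coef1}) and a Neumann series.
For the remaining $K$ it follows from Eq. (\ref{e.length}). Letting
$\Delta(z):=\bW(z)-e^{zx}$, we have
\[
\Omega(z)-x=\big(\Delta'(z)-x\Delta(z)\big)\bW(z)^{-1}.
\]
Cauchy's estimate for $\Delta'(b/2)$ now gives
\[
\sum_{k\ge2}(b/2)^{k-1}|\Omega_k|=\|\Omega(b/2)-x\|\le Ce^{-K/4},
\]
which implies Eq. (\ref{e.coef2}).
\end{proof}

\subsection{Passage to Operators}

\begin{lemma}\label{lem.taylor}
Let $D_1,\dots,D_m$ be bounded operators on a Banach space such that each
$e^{tD_l}$ is an isometry for $t\in\R$. For any vector $v$ and $q\ge1$, the
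distance from $e^{tD_m}\cdots e^{tD_1}v$ to its Taylor polynomial in $t$ of
degree $q-1$ is at most
\[
|t|^q\sum_{n_1+\dots+n_m=q}
\frac{\|D_m^{n_m}\cdots D_1^{n_1}v\|}{n_1!\cdots n_m!}.
\]
\end{lemma}

\begin{proof}
By Taylor's formula, $e^{tD_1}v=\sum_{n<q}t^nD_1^nv/n!+v'$ with
$\|v'\|\le|t|^q\|D_1^qv\|/q!$. This is the case $m=1$. In general we apply
$e^{tD_m}\cdots e^{tD_2}$ to this identity. The norm of $v'$ is unchanged, and
the $n$-th term is handled by induction on $m$ with $q-n$ in place of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.comm}]
Eq. (\ref{e.Omega}) also holds for $W_K$, with each $x_i$ replaced by $X_i$.
The Taylor polynomial of degree $K-2$ of $W_K'(t)W_K(t)^{-1}$ is therefore
\[
X+\sum_{k=2}^{K-1}t^{k-1}\Omega_k(X_1,\dots,X_d).
\]
The Dynkin--Specht--Wever theorem \cite[Theorem 1.4]{Reutenauer} states that a
homogeneous Lie polynomial, $\sum_I\omega_Ix_I$, of degree $k$ is equal to
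$k^{-1}\sum_I\omega_Ix_{[I]}$. Consequently,
\begin{equation}\label{e.dynkin}
\|\Omega_k(X_1,\dots,X_d)\|\le|\Omega_k|\,\alpha_k.
\end{equation}

Conjugation by a unitary is an isometry, so Lemma \ref{lem.taylor} with
$q=K-1$ applies to each summand of Eq. (\ref{e.Omega}). Collecting the terms
which contain the same bracket, the Taylor remainder has norm at most
$|t|^{K-1}\sum_{|I|=K}c_I\|X_{[I]}\|$, where $c_I$ is the coefficient of $x_I$
in
\[
\sum_{j=1}^Ne^{|a_N|y_N}\cdots e^{|a_{j+1}|y_{j+1}}\,|a_j|y_j.
\]
Replacing $|a_j|y_j$ by $e^{|a_j|y_j}-1$ can only increase the coefficients,
and it makes the sum telescope to $e^{|a_N|y_N}\cdots e^{|a_1|y_1}-1$. Thus
$2^{-K}c_I$ is at most the coefficient of $x_I$ in the ordered product of the
$\bS(|s_k-s_{k-1}|/2)$. By Eq. (\ref{e.Sbound}) that product has norm at most
$e^{\ell(\pi_K)}\le e^{2K}$, and so $c_I\le(2e^2)^K$.

Combining this with Eqs. (\ref{e.coef2}) and (\ref{e.dynkin}) shows, for
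$t\ge0$, that
\[
\|W_K'(t)W_K(t)^{-1}-X\|\le Ce^{-K/4}\sum_{k=2}^{K-1}(2/b)^k\alpha_kt^{k-1}
+(2e^2)^K\alpha_Kt^{K-1}.
\]
By unitarity the left side is the norm of the derivative of $e^{-tX}W_K(t)$.
Let $c_0:=\min(b/4,1/(2e^3))$. Integrating, we find for
$0\le\lambda t\le c_0$ that
\[
\|W_K(t)-e^{tX}\|\le C\Gamma e^{-K/4}\sum_{k\ge2}2^{-k}+\Gamma e^{-K}
\le C\Gamma e^{-K/4}.
\]
Eq. (\ref{e.comm}) follows by taking $t=T/r$ and using Eq. (\ref{e.tele}) with
$\beta=1$.
\end{proof}

\section{Proof of Corollary \ref{cor.flow}}\label{sec.5}

In this section $W_K(t)$ is the composition of flows obtained from Eq.
(\ref{e.WK}) by replacing $X_i$ with $V_i$, and $C'$ denotes constants
depending on $M$, the $V_i$, and $T$.

By compactness there are $\rho,\Lambda>0$ such that each $m\in M$ is the
origin of an analytic chart in which the $V_i$ extend holomorphically to the
complex ball of radius $\rho$, with $\sum_i\sup|V_i|\le\Lambda$. We may take
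these charts to be uniformly bi-Lipschitz. Let $z_0:=\rho/(2K\Lambda)$. In
$W_K(z)$ each field acts for a total time $(2K-1)|z|$. So for complex
$|z|\le z_0$ both $W_K(z)(m)$ and $e^{zV}(m)$ are defined and lie in the ball.
Their difference, $\sum_{k\ge1}\Delta_kz^k$, is holomorphic and bounded by
$2\rho$, whence
\begin{equation}\label{e.large}
|\Delta_k|\le2\rho z_0^{-k}.
\end{equation}

On the other hand, expanding each flow in its Lie series gives
\[
\Delta_k=\sum_{|I|=k}e_I\,(V_{i_k}\cdots V_{i_1}\mathrm{id})(0),
\]
where $e_I$ is the coefficient of $x_I$ in $\bW(1)-e^x$. By Eq.
(\ref{e.coef1}), $|e_I|\le Ce^{-K/4}b^{-k}$. Applying Cauchy's estimate $k$
times, with a loss of $\rho/k$ in the radius each time, we obtain
\begin{equation}\label{e.small}
|\Delta_k|\le Ce^{-K/4}b^{-k}\rho\,(k\Lambda/\rho)^k.
\end{equation}
For real $|t|\le bz_0$ we use Eq. (\ref{e.small}) when $k\le K$ and Eq.
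(\ref{e.large}) when $k>K$ to find
\[
\sum_k|\Delta_k||t|^k\le C\rho e^{-K/4}\sum_{k\le K}2^{-k}
+2\rho\sum_{k>K}b^k\le C\rho e^{-K/4}.
\]
Thus $W_K(t)$ is uniformly within $C'e^{-K/4}$ of $e^{tV}$.

Now let $r:=\lceil T/(bz_0)\rceil\le C'K$. The maps
$e^{(r-j)TV/r}\circ W_K(T/r)^j$, for $0\le j\le r$, lead from $e^{TV}$ to
$W_K(T/r)^r$. Consecutive maps are within $C'e^{-K/4}$ of each other, since
the Lipschitz constant of $e^{tV}$ is bounded for $0\le t\le T$. Hence
$W_K(T/r)^r$, which has at most $C'K^3\log^2K$ factors, is within
$C'Ke^{-K/4}$ of $e^{TV}$. This is at most $e^{-p}$ for some odd $K\le C'p$.
\qed

\section{Proof of Theorem \ref{thm.lower}}\label{sec.6}

After inserting zero coefficients we may write
\[
W=e^{b_NX_2}e^{a_NX_1}\cdots e^{b_1X_2}e^{a_1X_1}.
\]
In this section $(x,y)$ are coordinates on $\R^2$, and
$x_j:=a_1+\dots+a_j$ and $y_j:=b_1+\dots+b_j$, with $y_0:=0$.

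\subsection{Reduction to a Cubature Problem}

\begin{notation}
For a smooth function $f$ on $\R^2$ let
\[
\cL f:=\sum_{j=1}^N\big[f(x_j,y_j)-f(x_j,y_{j-1})\big]
-\int_0^1(\partial_yf)(s,s)\,ds.
\]
We call the $2N$ points in this sum the \textbf{vertices} of $W$. For a finite
sum $f=\sum_kc_ke^{i(\xi_kx+\zeta_ky)}$ with distinct real frequencies, let
$\|f\|_*:=\sum_k|c_k|$. This norm is submultiplicative. We say $f$ is
\textbf{admissible} if all $(\xi_k,\zeta_k)$ lie in $[-1,1]^2$.
\end{notation}

\begin{lemma}\label{lem.test}
Under the hypotheses of Theorem \ref{thm.lower}, every admissible $f$
satisfies $|\cL f|\le5N\sqrt\varepsilon\,\|f\|_*$.
\end{lemma}

\begin{proof}
It suffices to consider $f=e^{i(\xi x+\zeta y)}$ with $|\xi|,|\zeta|\le1$. Let
$E_\phi$ be the orthogonal projection of $\C^2$ onto $(\cos\phi,\sin\phi)$.
Then $\|E_\phi'\|=1$, $\|E_\phi''\|=2$, and the $(2,1)$ entry of $E_0'$ is
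$1$. Take $X_1=i\xi E_0$ and $X_2=i\zeta E_\phi$, and let $\psi(\phi)$ be the
$(2,1)$ entry of $W-e^{X_1+X_2}$. Thus $|\psi|\le\varepsilon$ and $\psi(0)=0$.

We have $e^{b_jX_2}=1+(e^{i\zeta b_j}-1)E_\phi$, and at $\phi=0$ all the
factors of $W$ are diagonal with lower entry $1$. The product rule and
Duhamel's formula therefore give
\[
\psi'(0)=\sum_{j=1}^N(e^{i\zeta b_j}-1)e^{i(\xi x_j+\zeta y_{j-1})}
-i\zeta\int_0^1e^{i(\xi+\zeta)s}ds=\cL f.
\]
Each unitary factor $e^{b_jX_2}$ has first and second derivatives in $\phi$ of
norm at most $2$ and $4$. The second derivative of $e^{X_1+X_2}$ has norm at
most $3$. Hence $|\psi''|\le4N^2+3\le7N^2$, and by Taylor's formula,
\[
|\psi'(0)|\le\varepsilon/\phi+\tfrac72N^2\phi\quad\forall~\phi>0.
\]
The choice $\phi=\sqrt\varepsilon/N$ completes the proof.
\end{proof}

Our test functions will be polynomials in
\[
U:=\nu\sin\frac{x-1/2}{\nu}\quad\text{and}\quad Z:=\nu\sin\frac{y-x}{\nu},
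\]
where $\nu\ge3$ is an integer. We have $\|U\|_*=\|Z\|_*=\nu$, and every
polynomial in $(U,Z)$ of total degree at most $\nu$ is admissible. On the
diagonal $Z=0$ and $\partial_yZ=1$. As $x$ runs over $[0,1]$, the function $U$
increases with slope at most one and covers $[-1/4,1/4]$. So for every real
polynomial $Q$, the function $f=Z\,Q(U,Z)^2$ satisfies
\begin{equation}\label{e.diag}
\int_0^1(\partial_yf)(s,s)\,ds\ge\int_{-1/4}^{1/4}Q(u,0)^2du.
\end{equation}

\subsection{Arbitrary Formulas}

Take $\nu=2N+1$, $u_j:=U(x_j)$, and $f:=Z\prod_{j=1}^N(U-u_j)^2$. Then $f$ is
admissible, vanishes at all the vertices, and has
$\|f\|_*\le\nu(2\nu)^{2N}$. The mean of $\log|u-u_j|$ over $[-1/4,1/4]$ is at
least $-\log(4e)$. By Jensen's inequality and Eq. (\ref{e.diag}),
$|\cL f|\ge\frac12(4e)^{-2N}$. Lemma \ref{lem.test} now gives
$p\le CN\log(2N)$, which implies item 1. of Theorem \ref{thm.lower}.

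\subsection{Confined Formulas}

Suppose that $W$ is $R$-confined and let $R':=R+1$, so that $|U|\le R'$ at
every vertex. Let $\gamma=\gamma(R')$ be the integer in Lemma \ref{lem.weight}
of the Appendix and set
\[
m:=\lceil\sqrt{2N}\,\rceil,\quad m':=(2\gamma+1)m,\quad\nu:=2(m+m')+1,
\]
and $\rho:=\big(128N(m+1)^2m'^2\big)^{-1}$.

As $(m+1)^2>2N$, some nonzero real polynomial of degree at most $m$ in each of
$U$ and $Z$ vanishes at all the vertices. We multiply it by
$(1-U^2/R'^2)^{\gamma m}$ and write the result as $\sum_{l=0}^mq_l(U)Z^l$.
Then $\deg q_l\le m'$ and, by Lemma \ref{lem.weight},
\[
\|q_l\|:=\max_{|u|\le R'}|q_l(u)|=\max_{|u|\le1/4}|q_l(u)|.
\]
The coefficient $q_0$ might be very small, so we divide out a suitable power
of $Z$. Choose $k$ to maximize $\|q_k\|\rho^k$ and rescale so that
$\|q_k\|=1$. We then have $\|q_l\|\le\rho^{k-l}$ for all $l$. Let
\[
Q:=\sum_{l=k}^mq_l(U)Z^{l-k}\quad\text{and}\quad f:=ZQ^2.
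\]
The total degree of $f$ is at most $\nu$, so $f$ is admissible.

\textbf{(1) The vertices.} At a vertex with $|Z|\le\rho$ we have
$|Q|\le m+1$. At a vertex with $|Z|>\rho$, the vanishing of
$\sum_lq_l(U)Z^l$ gives
\[
|Q|=\Big|\sum_{l<k}q_l(U)Z^{l-k}\Big|\le m\rho/|Z|.
\]
In both cases $|f|\le(m+1)^2\rho$. Hence the vertices contribute at most
$2N(m+1)^2\rho=1/(64m'^2)$ to $|\cL f|$.

\textbf{(2) The diagonal.} By Markov's inequality, $|q_k'|\le4m'^2$ on
$[-1/4,1/4]$. Since $|q_k|$ attains the value $1$ there, $|q_k|\ge1/2$ on a
subinterval of length $1/(8m'^2)$. The right side of Eq. (\ref{e.diag}) is
thus at least $1/(32m'^2)$, and together with step (1) this shows
\[
|\cL f|\ge1/(64m'^2).
\]

\textbf{(3) The norm.} Each $q_l$ is bounded by $\rho^{-m}$ on $[-1,1]$. By
Eq. (\ref{e.bern}) and Cauchy's estimate on the unit circle, its coefficients
are at most $3^{m'}\rho^{-m}$. Therefore
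\[
\|f\|_*\le\nu\big[(m+1)(m'+1)3^{m'}\rho^{-m}\nu^{m+m'}\big]^2
\le\exp\big(C(R)\sqrt N\log(2N)\big).
\]

Inserting the last two estimates into Lemma \ref{lem.test} gives
$p\le C(R)\sqrt N\log(2N)$. If $N\le p^2$, then $\log(2N)\le3\log p$ and item
2. of Theorem \ref{thm.lower} follows. If $N>p^2$ it holds trivially.\qed

\section{Appendix: Elementary Estimates}

\begin{lemma}\label{lem.sigma}
The function $\sigma$ in Eq. (\ref{e.sigma}) is holomorphic near the strip
$|\im z|\le2$, where it satisfies $|\sigma(z)|\le3/2$ and
$|\sigma'(z)|\le Ce^{-|\re z|}$.
\end{lemma}

\begin{proof}
Write $z=4(u+iv)$ with $|v|\le1/2$, so that $\sinh(z/4)=a+ia'$ with
$a=\sinh u\cos v$ and $a'=\cosh u\sin v$. If $|a'|\le\pi/2$, then
$\re(1+e^{-a-ia'})\ge1$. Otherwise $\cosh u>\pi$, hence $|a|>2$, and
$|1+e^{-a-ia'}|\ge1-e^{-2}>2/3$. This proves the first two assertions. For
$u\ge0$,
\[
|\sigma'(z)|=\tfrac14|\cosh(z/4)|\,e^{-a}|\sigma(z)|^2
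\le\cosh(u)\,e^{-\frac78\sinh u}\le Ce^{-4u}.
\]
Since $\sigma(-z)=1-\sigma(z)$, the function $\sigma'$ is even and the proof
is complete.
\end{proof}

We recall the inequalities of Markov and Bernstein, see \cite{BE}. If $q$ is a
polynomial of degree at most $m$ with $|q|\le1$ on $[-1,1]$, then
$|q'|\le m^2$ on $[-1,1]$ and
\begin{equation}\label{e.bern}
|q(z)|\le\max_\pm\big|z\pm\sqrt{z^2-1}\big|^m\le(2|z|+1)^m
\quad\forall~z\in\C.
\end{equation}

\begin{lemma}\label{lem.weight}
For each $R\ge1$ there is an integer $\gamma=\gamma(R)\ge1$ such that, for
every $m\ge1$ and every polynomial $q$ of degree at most $m$, the maximum of
$(1-u^2/R^2)^{\gamma m}|q(u)|$ over $[-R,R]$ is attained in $[-1/4,1/4]$.
\end{lemma}

\begin{proof}
We may assume that $\max_{|u|\le1/8}|q(u)|=1$. The weighted maximum over
$[-1/8,1/8]$ is then at least $(1-1/(64R^2))^{\gamma m}$. By Eq.
(\ref{e.bern}), the weighted function is at most
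$(17R)^m(1-1/(16R^2))^{\gamma m}$ when $1/4\le|u|\le R$. It suffices to choose
$\gamma$ so large that
\[
17R\Big(1-\frac1{16R^2}\Big)^{\gamma}\le\Big(1-\frac1{64R^2}\Big)^{\gamma}.
\qedhere
\]
\end{proof}

\end{document}
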